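\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cx{\le_{\rm cx}}
\def\tr{{\rm tr}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf A short proof of the characterization of coupling-convex diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jourdain has shown that the law of a driftless diffusion with diffusion matrix $a$ is convex, or equivalently coupling-convex, in its starting position exactly when all the functions $x\mapsto\sqrt{\zeta^*a(x)\zeta}$ are convex. His proof relies on a theorem of Gu\'eant on Gaussian mixtures and on a measurable selection theorem. We give a short self-contained proof of the full statement which uses neither. The main step is the simultaneous diagonalization of two quadratic forms. It also yields Gu\'eant's theorem in a few lines.
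\end{abstract}

The convex comparison of diffusions was initiated by Hajek~\cite{Hajek}. In dimension one, the semigroup of a driftless diffusion preserves convex functions, as shown by El Karoui, Jeanblanc and Shreve~\cite{EKJS}. In higher dimension this requires a condition, which was identified by Lions and Musiela~\cite{LM}. Convex functionals of the whole path were studied through Euler schemes by Pag\`es~\cite{Pages}, and the one-dimensional diffusions which propagate their convexity were characterized by Jourdain and Pag\`es~\cite{JP1d}.

Jourdain~\cite[Theorem 2.10]{J} recently obtained the characterization in every dimension, as an equivalence between seven assertions (Theorem~\ref{main} below). The difficult implication leads from the convexity of the scalar functions $x\mapsto\sqrt{\zeta^*a(x)\zeta}$ to a matrix inequality. It had been left open in~\cite{JPmix}. In~\cite{J}, it is extracted for non-singular matrices from the proof of a theorem of Gu\'eant~\cite[Theorem 4]{G}, which treats the plane first and then proceeds by induction on the dimension, and it is extended to singular matrices by approximation. The resulting Gaussian couplings are then selected measurably, by the Arsenin--Kunugui theorem, and chained into a coupling of two Euler schemes.

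We simplify this proof in two places. The main one is the matrix inequality, which we obtain directly, in all dimensions and for singular matrices as well (Lemma~\ref{factor}). It was known in~\cite{JPmix} when the three covariance matrices involved can be diagonalized by the same congruence. Our point is that, after a separation argument, only \emph{two} matrices have to be diagonalized, and this is always possible. Secondly, we never couple the Euler schemes step by step. We propagate plain convexity and produce the coupling at the end, by one application of Strassen's theorem, which is needed anyway for the last assertion of Theorem~\ref{main}. The measurable selection, the coupled Markov chain and the induction which compares it with a third scheme all disappear.

The other ingredients come from~\cite{J} and are proved again below. They are the passage from convexity to coupling-convexity (Lemma 1.4 and Remark 2.7 there), the preservation of convexity by one Euler step, the passage to the limit, and the small-time argument of Remark 3.2 there. We use this last argument in place of the expansion of covariance matrices in the original proof.

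Section~\ref{secprel} contains the finite-dimensional tools. The theorem is stated in Section~\ref{secmain} and proved in Section~\ref{secproof}.

\medskip
\noindent{\sc Notation}
\begin{itemize}
\item $M^*$ is the transpose of a matrix $M$ and $|\cdot|$ is the Euclidean norm of vectors and matrices. A matrix $U\in\R^{d\times d}$ is a contraction if $|U\zeta|\le|\zeta|$ for all $\zeta\in\R^d$.
\item ${\cal S}_+(d)$ is the cone of symmetric positive semi-definite $d\times d$ matrices, and $M\le N$ means $N-M\in{\cal S}_+(d)$.
\item ${\cal L}(X)$ is the law of $X$, and ${\cal N}_d(0,C)$ is the centred Gaussian law with covariance $C$.
\item ${\cal C}_t$ is the space $C([0,t],\R^d)$ with the supremum norm $\|\cdot\|$.
\item Whenever $\alpha\in[0,1]$ and $x,y\in\R^d$ are given, we set $\beta=1-\alpha$ and $z=\alpha x+\beta y$.
\end{itemize}

\section{Preliminaries on convex order and convex order couplings}\label{secprel}

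\subsection{Convex order}
Let $E$ be $\R^m$ or ${\cal C}_t$, and let ${\cal P}_1(E)$ be the set of probability measures on $E$ with a finite first moment. For $\mu,\nu\in{\cal P}_1(E)$, the relation $\mu\cx\nu$ means that $\int\varphi\,d\mu\le\int\varphi\,d\nu$ for all lower semi-continuous convex $\varphi:E\to\R$. Lipschitz convex test functions suffice, by monotone convergence. Indeed, $\varphi$ is the increasing limit of the functions $u\mapsto\inf_v(\varphi(v)+k\|u-v\|)$, which are finite, convex and Lipschitz for large $k$.

\begin{Definition}
A map $\R^d\ni x\mapsto\mu^x\in{\cal P}_1(E)$ is
\begin{itemize}
\item convex if $\mu^z\cx\alpha\mu^x+\beta\mu^y$ for all $(x,y,\alpha)\in\R^d\times\R^d\times[0,1]$,
\item coupling-convex if, for all such $(x,y,\alpha)$, there is a random pair $(X,Y)$ with $X\sim\mu^x$, $Y\sim\mu^y$ and $\mu^z\cx{\cal L}(\alpha X+\beta Y)$.
\end{itemize}
\end{Definition}

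\begin{Remark}\label{obvious}
Coupling-convexity implies convexity, because $\varphi(\alpha X+\beta Y)\le\alpha\varphi(X)+\beta\varphi(Y)$ for convex $\varphi$. Both properties pass to the images of the measures $\mu^x$ under a continuous linear map $\Lambda$, because $\varphi\circ\Lambda$ is again convex and lower semi-continuous.
\end{Remark}

\subsection{Existence of convex order couplings}
We use Strassen's theorem \cite[Theorem 8]{Strassen}: if $\mu\cx\nu$ in ${\cal P}_1(\R^m)$, there are random vectors $Z\sim\mu$ and $Z'\sim\nu$ such that $\E[Z'|Z]=Z$. The next lemma and its proof are a condensed form of \cite[Lemma 1.4]{J}.

\begin{Lemma}\label{lift}
A map $\R^d\ni x\mapsto\mu^x\in{\cal P}_1(\R^m)$ is coupling-convex if and only if $x\mapsto\delta_x\otimes\mu^x$ is convex.
\end{Lemma}
\noindent{\bf Proof.} If $(X,Y)$ is as in the definition and $\varphi:\R^d\times\R^m\to\R$ is convex, then
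$$\int\varphi(z,w)\mu^z(dw)\le\E[\varphi(z,\alpha X+\beta Y)]\le\alpha\E[\varphi(x,X)]+\beta\E[\varphi(y,Y)].$$

For the converse we may suppose $x\ne y$ and $0<\alpha<1$, the other cases being trivial. Strassen's theorem provides $Z\sim\mu^z$ and $(J,R)\sim\alpha\,\delta_x\otimes\mu^x+\beta\,\delta_y\otimes\mu^y$ with $\E[(J,R)|Z]=(z,Z)$. Since $J\in\{x,y\}$, the equality $\E[J|Z]=z$ forces $\P(J=x|Z)=\alpha$, so $J$ and $Z$ are independent. The two conditional laws of $(Z,R)$ given $J=x$ and given $J=y$ thus have the same first marginal $\mu^z$. Gluing them along it, we get a triple $(Z,X,Y)$ in which $(Z,X)$ has the first law and $(Z,Y)$ the second. Then $X\sim\mu^x$, $Y\sim\mu^y$ and, for bounded measurable $g:\R^m\to\R$,
$$\E[g(Z)(\alpha X+\beta Y)]=\E[g(Z)R]=\E[g(Z)Z].$$
Hence $\E[\alpha X+\beta Y|Z]=Z$, and Jensen's inequality gives $\mu^z\cx{\cal L}(\alpha X+\beta Y)$.\hfill$\Box$

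\subsection{Convex order couplings for Gaussian distributions}
Recall that for any $H,K\in{\cal S}_+(d)$ there are a basis $(v_i)$ of $\R^d$ made of unit vectors, in general not orthogonal, and numbers $\lambda_i,\kappa_i\ge0$ such that
\begin{equation}\label{diag}
H=\sum_{i=1}^d\lambda_iv_iv_i^*,\qquad K=\sum_{i=1}^d\kappa_iv_iv_i^*.
\end{equation}
Indeed, $H+K$ defines a scalar product on its range, which therefore has a basis orthogonal for both forms $H+K$ and $H$. Adding a basis of $\ker(H+K)=\ker H\cap\ker K$ gives a basis of $\R^d$ orthogonal for both $H$ and $K$. The vectors $v_i$ are obtained by normalizing its dual basis.

\begin{Lemma}\label{factor}
Let $S,A,B\in\R^{d\times d}$ satisfy $|S\zeta|\le|A\zeta|+|B\zeta|$ for all $\zeta\in\R^d$. Then $S=UA+VB$ for some contractions $U$ and $V$.
\end{Lemma}
\noindent{\bf Proof.} The matrices $UA+VB$, where $U,V$ are contractions, form a compact convex set. By the separation theorem, it suffices to find, for each $M\in\R^{d\times d}$, contractions $U,V$ such that $\tr(SM)\le\tr((UA+VB)M)$.

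By polar decomposition, choose $U,V$ orthogonal such that $H=UAM$ and $K=VBM$ belong to ${\cal S}_+(d)$. The hypothesis at $M\zeta$ reads $|SM\zeta|\le|H\zeta|+|K\zeta|$. Write $H,K$ as in \eqref{diag} and let $(u_i)$ be the basis dual to $(v_i)$, so that $Hu_i=\lambda_iv_i$, $Ku_i=\kappa_iv_i$ and $\sum_iu_iv_i^*=I_d$. Since $|v_i|=1$,
\begin{equation*}
\tr(SM)=\sum_iv_i^*SMu_i\le\sum_i\big(|Hu_i|+|Ku_i|\big)=\sum_i(\lambda_i+\kappa_i)=\tr(H+K).\tag*{$\Box$}
\end{equation*}

\begin{Proposition}\label{gauss}
For $C,C_1,C_2\in{\cal S}_+(d)$ and $\alpha\in[0,1]$, each of the following assertions implies the next.
\begin{itemize}
\item[(a)] $\sqrt{\zeta^*C\zeta}\le\alpha\sqrt{\zeta^*C_1\zeta}+\beta\sqrt{\zeta^*C_2\zeta}$ for all $\zeta\in\R^d$.
\item[(b)] There is $\Theta\in\R^{d\times d}$ such that
$$\Gamma:=\begin{pmatrix}C_1&\Theta\\ \Theta^*&C_2\end{pmatrix}\in{\cal S}_+(2d)\quad\mbox{and}\quad C\le\alpha^2C_1+\alpha\beta(\Theta+\Theta^*)+\beta^2C_2.$$
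\item[(c)] There is a random pair $(N_1,N_2)$ with $N_i\sim{\cal N}_d(0,C_i)$ and ${\cal N}_d(0,C)\cx{\cal L}(\alpha N_1+\beta N_2)$.
\end{itemize}
\end{Proposition}
\noindent{\bf Proof.} Assume (a). Lemma~\ref{factor} applies to $(C^{1/2},\alpha C_1^{1/2},\beta C_2^{1/2})$ and gives $C^{1/2}=\alpha D_1+\beta D_2$, where $D_1=UC_1^{1/2}$ and $D_2=VC_2^{1/2}$ satisfy $D_i^*D_i\le C_i$. For $\Theta=D_1^*D_2$, we therefore have
$$\Gamma\ge(D_1\;\;D_2)^*(D_1\;\;D_2)\ge0.$$
Multiplying the first inequality by $(\alpha I_d\;\;\beta I_d)$ on the left and by its transpose on the right completes the proof of (b).

Assume (b) and take $(N_1,N_2)\sim{\cal N}_{2d}(0,\Gamma)$, as in~\cite{JPmix}. The covariance of $\alpha N_1+\beta N_2$ is at least $C$. This vector is thus distributed as $N+N'$, where $N\sim{\cal N}_d(0,C)$ and $N'$ is an independent centred Gaussian vector. Jensen's inequality gives (c).\hfill$\Box$

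\begin{Remark}
Assertion (c) implies ${\cal N}_d(0,C)\cx\alpha{\cal N}_d(0,C_1)+\beta{\cal N}_d(0,C_2)$, and testing this relation with $w\mapsto|\zeta^*w|$ gives back (a). We have therefore also proved \cite[Theorem 4]{G}.
\end{Remark}

\begin{Remark}
No priority is claimed for the statement of Lemma~\ref{factor}. For $B=0$ it is the lemma of Douglas~\cite{Douglas}, and in general it is a reformulation of the implication (a)$\Rightarrow$(b) of \cite{G,J}. Its hypothesis says that an ellipsoid lies in the Minkowski sum of two others, and such inner ellipsoids are studied by Kurzhanski and V\'alyi~\cite{KV}. The idea of computing the trace in a basis where the images under the two matrices are parallel is borrowed from the optimal measurement of Fuchs and Caves~\cite{FC} for the fidelity of two quantum states.
\end{Remark}

\section{Main result}\label{secmain}
Let $a:\R^d\to{\cal S}_+(d)$ be measurable, $\sigma=a^{1/2}$ and $L\varphi=\frac12\tr(a\nabla^2\varphi)$. A probability measure on ${\cal C}_t$ solves the martingale problem $(MP^x_{\le t})$ if, under it, the canonical process $\xi$ starts from $x$ and
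$$M^\varphi_s=\varphi(\xi_s)-\varphi(x)-\int_0^sL\varphi(\xi_r)dr,\qquad s\in[0,t],$$
is a martingale for every $\varphi\in C_c^\infty(\R^d)$. The martingale problem is well-posed if there is exactly one solution $P^x_{\le t}$ for every $(t,x)\in\R_+\times\R^d$. These solutions are then consistent under restriction of the time interval. We write $P^x_t$ for the law of $\xi_t$ and $P^x_{0,t}=\delta_x\otimes P^x_t$ for that of $(\xi_0,\xi_t)$. The assumptions are those of~\cite{J}.
\begin{description}
\item[(A1)] The map $a$ is continuous and $\sup_{x\in\R^d}|a(x)|/(1+|x|^2)<\infty$.
\item[(A2)] For every $(t,x)\in\R_+\times\R^d$, the problem $(MP^x_{\le t})$ has at most one solution.
\end{description}
Under {\bf (A1)}, $\sigma$ is continuous with at most linear growth. Given $t>0$ and $n\in\N^*$, the Euler scheme with step $h=t/n$ is
\begin{equation}\label{euler}
X^x_0=x,\qquad X^x_{k+1}=X^x_k+\sqrt h\,\sigma(X^x_k)G_{k+1},\qquad 0\le k<n,
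\end{equation}
where the $G_k$ are independent with law ${\cal N}_d(0,I_d)$. Let $i_n:(\R^d)^{n+1}\to{\cal C}_t$ be the linear map which sends $(x_0,\dots,x_n)$ to the piecewise affine interpolation of the points $(kh,x_k)$, and let $P^{n,x}_{\le t}$ be the law of $i_n(X^x_0,\dots,X^x_n)$. For $t=0$ we set $P^{n,x}_{\le0}=\delta_x$. The following fact is classical (compare \cite[Proposition 2.3]{J}). A proof is included at the end of Section~\ref{secproof}.

\begin{Proposition}\label{conv}
Under {\bf (A1)} and {\bf (A2)}, the martingale problem is well-posed. For every $(t,x)$, the measures $P^{n,x}_{\le t}$ converge weakly to $P^x_{\le t}$ as $n\to\infty$, and
$$\int\|\xi\|^4P^x_{\le t}(d\xi)\le\sup_n\int\|\xi\|^4P^{n,x}_{\le t}(d\xi)<\infty.$$
\end{Proposition}

\begin{Theorem}[Jourdain]\label{main}
Under {\bf (A1)} and {\bf (A2)}, the following assertions are equivalent.
\begin{itemize}
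\item[(i)] The function $x\mapsto\sqrt{\zeta^*a(x)\zeta}$ is convex for every $\zeta\in\R^d$.
\item[(ii)] For every $(x,y,\alpha)\in\R^d\times\R^d\times[0,1]$, there is $\Theta\in\R^{d\times d}$ such that
$$\begin{pmatrix}a(x)&\Theta\\ \Theta^*&a(y)\end{pmatrix}\in{\cal S}_+(2d)\quad\mbox{and}\quad a(\alpha x+\beta y)\le\alpha^2a(x)+\alpha\beta(\Theta+\Theta^*)+\beta^2a(y).$$
\item[(iii)] The map $x\mapsto P^{n,x}_{\le t}$ is coupling-convex for every $n\in\N^*$ and $t\ge0$.
\item[(iv)] The map $x\mapsto P^x_{\le t}$ is coupling-convex for every $t\ge0$.
\item[(v)] The map $x\mapsto P^x_t$ is coupling-convex for every $t\ge0$.
\item[(vi)] The map $x\mapsto P^x_{0,t}$ is convex for every $t\ge0$.
\item[(vii)] The map $x\mapsto P^x_{\le t}$ is convex for every $t\ge0$.
\end{itemize}
If one only assumes that the martingale problem is well-posed and that $P^x_{\le t}\in{\cal P}_1({\cal C}_t)$ for all $(t,x)$, then $(iv)\Rightarrow(v)\Leftrightarrow(vi)$ still holds.
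\end{Theorem}

\section{Proof of the main result}\label{secproof}
\noindent{\bf Proof of Theorem~\ref{main}.} Remark~\ref{obvious} gives $(iv)\Rightarrow(v)$ and $(iv)\Rightarrow(vii)\Rightarrow(vi)$, and Lemma~\ref{lift} gives $(v)\Leftrightarrow(vi)$. This uses only well-posedness and first moments, so the last assertion is proved. The implication $(i)\Rightarrow(ii)$ is (a)$\Rightarrow$(b) in Proposition~\ref{gauss}, with $(C,C_1,C_2)=(a(z),a(x),a(y))$. Three implications remain, for which we assume {\bf (A1)} and {\bf (A2)}. There is nothing to prove at $t=0$, so we take $t>0$.

\medskip
{\bf Proof of $(ii)\Rightarrow(iii)$.} Let $f:(\R^d)^{k+2}\to\R$ be convex with at most linear growth, and set
$$Tf(x_0,\dots,x_k)=\E\big[f\big(x_0,\dots,x_k,x_k+\sqrt h\,\sigma(x_k)G_1\big)\big].$$
By {\bf (A1)}, $Tf$ has at most linear growth. To see that it is convex, let ${\bf x},{\bf y}\in(\R^d)^{k+1}$ have last components $x,y$, and let ${\bf z}=\alpha{\bf x}+\beta{\bf y}$. By $(ii)$, Proposition~\ref{gauss} provides a pair $(N_1,N_2)$ as in (c) for the matrices $(a(z),a(x),a(y))$. Hence
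\begin{align*}
Tf({\bf z})&\le\E\big[f\big({\bf z},z+\sqrt h(\alpha N_1+\beta N_2)\big)\big]\\
&\le\alpha\E\big[f({\bf x},x+\sqrt hN_1)\big]+\beta\E\big[f({\bf y},y+\sqrt hN_2)\big]=\alpha Tf({\bf x})+\beta Tf({\bf y}).
\end{align*}
Applying this $n$ times, we see that $x\mapsto T^nf(x)=\E[f(X^x_0,\dots,X^x_n)]$ is convex for every Lipschitz convex $f:(\R^d)^{n+1}\to\R$. In other words, $x\mapsto\mu^x={\cal L}(X^x_0,\dots,X^x_n)$ is convex. As $X^x_0=x$, the measure $\delta_x\otimes\mu^x$ is the image of $\mu^x$ under the linear map which repeats the first component, so it is convex in $x$ too. By Lemma~\ref{lift}, $x\mapsto\mu^x$ is coupling-convex, and so is its image $x\mapsto P^{n,x}_{\le t}$ under $i_n$.

\medskip
{\bf Proof of $(iii)\Rightarrow(iv)$.} Fix $(x,y,\alpha)$. By $(iii)$, there are pairs $(\xi^n,\eta^n)$ with marginal laws $P^{n,x}_{\le t}$ and $P^{n,y}_{\le t}$ such that
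$$\int F\,dP^{n,z}_{\le t}\le\E[F(\alpha\xi^n+\beta\eta^n)]\quad\mbox{for every Lipschitz convex }F:{\cal C}_t\to\R.$$
The marginal laws converge by Proposition~\ref{conv}, so the pairs are tight. A subsequence converges in law to a pair $(\xi,\eta)$ with marginal laws $P^x_{\le t}$ and $P^y_{\le t}$. The bound on the fourth moments gives uniform integrability on both sides of the inequality, and in the limit we obtain $P^z_{\le t}\cx{\cal L}(\alpha\xi+\beta\eta)$.

\medskip
{\bf Proof of $(vi)\Rightarrow(i)$.} Fix $\zeta\in\R^d$. Since $(v,w)\mapsto|\zeta^*(w-v)|$ is convex, $(vi)$ shows that
$$g_t(x)=\frac1{\sqrt t}\int|\zeta^*(w-x)|\,P^x_t(dw)$$
is a convex function of $x$. A solution of the martingale problem is the law of a weak solution of the associated stochastic differential equation \cite[Chapter 5, Propositions 4.6 and 4.11]{KS}. Thus $P^x_{\le1}$ is the law of a process $Y_t=x+\int_0^t\sigma(Y_s)dW_s$, where $W$ is a $d$-dimensional Brownian motion. By It\^o's isometry,
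$$\frac1t\,\E\big[|Y_t-x-\sigma(x)W_t|^2\big]=\int_0^1\E\big[|\sigma(Y_{tu})-\sigma(x)|^2\big]du.$$
This tends to $0$ as $t\to0+$ by dominated convergence, in view of {\bf (A1)} and $\E[\|Y\|^2]<\infty$. Therefore $g_t(x)\to\E[|\zeta^*\sigma(x)W_1|]=\sqrt{2/\pi}\,\sqrt{\zeta^*a(x)\zeta}$. A pointwise limit of convex functions is convex, so $(i)$ holds.\hfill$\Box$

\bigskip
\noindent{\bf Proof of Proposition~\ref{conv}.} Fix $x$ and $t>0$, the case $t=0$ being trivial. Write $X_k=X^x_k$, ${\cal F}_k$ for the $\sigma$-field generated by $G_1,\dots,G_k$, and $\xi^n=i_n(X_0,\dots,X_n)$. The constants $c$ below do not depend on $n$. By \eqref{euler} and {\bf (A1)}, $(X_k)$ is a martingale with moments of all orders. For $j\le k$, the Burkholder--Davis--Gundy and Cauchy--Schwarz inequalities give
$$\E\Big[\max_{j\le l\le k}|X_l-X_j|^4\Big]\le c\,\E\Big[\Big(\sum_{l=j}^{k-1}|X_{l+1}-X_l|^2\Big)^2\Big]\le c\,(k-j)h^2\sum_{l=j}^{k-1}\big(1+\E[|X_l|^4]\big).$$
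For $j=0$, since $kh\le t$, the discrete Gronwall lemma yields $\E[\|\xi^n\|^4]\le c$. Inserting this in the right-hand side, we get $\E[|\xi^n_s-\xi^n_r|^4]\le c|s-r|^2$ when $r$ and $s$ are grid points. The same bound follows within one cell of the grid, where $\xi^n$ is affine, and then for all $r,s$ by the triangle inequality in $L^4$. By Kolmogorov's criterion, $(P^{n,x}_{\le t})_n$ is tight.

Let $P$ be a weak limit point. Clearly $P(\xi_0=x)=1$. Let $\varphi\in C_c^\infty(\R^d)$ and $0\le r<s\le t$, and let $g:{\cal C}_t\to\R$ be a bounded continuous function of the path restricted to $[0,r]$. With $j=\lceil r/h\rceil$ and $k=\lceil s/h\rceil$, set
$$F_n(\xi)=g(\xi)\sum_{l=j}^{k-1}\big(\varphi(\xi_{(l+1)h})-\varphi(\xi_{lh})-hL\varphi(\xi_{lh})\big).$$
By Taylor's formula,
$$\big|\E[\varphi(X_{l+1})-\varphi(X_l)\,|\,{\cal F}_l]-hL\varphi(X_l)\big|\le c\,h^{3/2}(1+|X_l|^3).$$
As $g(\xi^n)$ is ${\cal F}_j$-measurable, it follows that $|\E[F_n(\xi^n)]|\le c\,nh^{3/2}\to0$. Since $L\varphi$ is continuous with compact support, the functions $F_n$ are uniformly bounded and converge, uniformly on compact subsets of ${\cal C}_t$, to the continuous function $g\cdot(M^\varphi_s-M^\varphi_r)$. Hence $\int g\cdot(M^\varphi_s-M^\varphi_r)\,dP=0$, and $P$ solves $(MP^x_{\le t})$. By {\bf (A2)}, $P$ is the only solution and the whole sequence converges to it. The moment bound passes to $P$ by Fatou's lemma.\hfill$\Box$

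\end{document}
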